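\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, a4wide}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cZ{\mathcal Z}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\cC{\mathcal C}
\def\cov{{\rm Cov}}
\def\tr{{\rm tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Symmetric cones and local minima of the Mahler volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the convex bodies at which the Mahler volume has a local minimum. First, we show that in every dimension $n \geq 5$ there are strict local minimizers that are not polytopes, and that they give equality in Klartag's inequality for the covariance matrices of a local minimizer and its polar. Second, we determine which sections of symmetric cones are local minimizers, with a stability estimate of optimal order. Third, we observe that in dimensions $n \leq 3$ the simplex is the only strict local minimizer.
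\end{abstract}

\section{Introduction}

This paper is about the local minima of the product of the volumes of a convex body and its polar. Let $K \subseteq \RR^n$ be a convex body with the origin in its interior, and let $K^{\circ}$ consist of all $y$ such that $\langle x, y \rangle \leq 1$ for $x \in K$. The {\it Mahler volume} and its affinely invariant version are
$$ s(K) = Vol_n(K) \cdot Vol_n(K^{\circ}), \qquad \bar{s}(K) = \min_z s(K - z). $$
The minimum is attained only at the Santal\'o point of $K$, which depends continuously on $K$. We call $K_0$ a {\it local minimizer} if $s(K) \geq s(K_0)$ for all $K$ in a Hausdorff neighborhood of $K_0$. It is {\it strict} if equality in this neighborhood occurs only for linear images of $K_0$.

\smallskip Write $\cov(K)$ for the covariance matrix of the uniform measure on $K$, and define the isotropic constant by $L_K^{2n} = \det \cov(K) / Vol_n(K)^2$. Klartag \cite[Theorem 1.1]{Kl} proved that every local minimizer satisfies
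\begin{equation}
\cov(K^{\circ}) \geq (n+2)^{-2} \, \cov(K)^{-1} \qquad \text{and} \qquad L_K \, L_{K^{\circ}} \, s(K)^{1/n} \geq \frac{1}{n+2}. \label{eq_kl}
\end{equation}
Another proof was given by Balacheff, Solanes and Tzanev \cite{BST}. Let $\Delta^n$ be a simplex with barycenter at the origin. Klartag deduced from (\ref{eq_kl}) that a global minimizer has $\max \{ L_K, L_{K^{\circ}} \} \geq L_{\Delta^n}$, and that the strong slicing conjecture $L_K \leq L_{\Delta^n}$ implies Mahler's conjecture $s(K) \geq s(\Delta^n)$. Since then, Chen, Li, Xi and Xu \cite{CLXX} have proven Mahler's conjecture for $n=3$. Two recent preprints by OpenAI \cite{O1, O2}, which we do not use, establish both conjectures in all dimensions, with simplices as the only extremizers.

\smallskip These results do not tell us which bodies satisfy the hypothesis of Klartag's theorem. Kim and Reisner \cite{KR} showed that the simplex is a strict local minimizer, extending the method that Nazarov, Petrov, Ryabogin and Zvavitch \cite{NPRZ} had introduced for the cube in the centrally-symmetric class; see also Kim \cite{Kim}. To our knowledge no other local minimizer among all convex bodies has been found. A local minimizer has no point of positive Gauss curvature, see Reisner, Sch\"utt and Werner \cite{RSW} and also Harrell, Henrot and Lamboley \cite{HHL}. In the opposite direction, Meyer and Reisner \cite{MR2} proved that the only local maximizers of $\bar{s}$ are ellipsoids.

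The strongest conceivable form of Klartag's theorem would therefore say that every local minimizer is a simplex. More modestly, one could hope that local minimizers are polytopes, or that the simplex is the only one with equality in (\ref{eq_kl}). All three statements are false.

\begin{theorem} For every $n \geq 5$ there is a strict local minimizer $K \subseteq \RR^n$ of the Mahler volume which is not a polytope, and for which both inequalities in (\ref{eq_kl}) are equalities. For $n \leq 3$, every strict local minimizer is a simplex. \label{thm_dim}
\end{theorem}

The five-dimensional example is the set of real, positive semi-definite $3 \times 3$ matrices of trace one, translated so that its barycenter is the origin. Its Mahler volume is $(\pi^4 / 32) \cdot s(\Delta^5)$.

\smallskip A closed convex cone is {\it symmetric} if it is homogeneous and it is self-dual with respect to some scalar product. Such a cone splits uniquely into irreducible factors. Each factor is a ray, a Lorentz cone of dimension at least three, or the cone of positive semi-definite Hermitian $r \times r$ matrices, $r \geq 3$, over the reals, the complex numbers, the quaternions or (for $r = 3$) the octonions. By \cite[Theorem 1.4]{Kl}, all centered sections of these cones give equality in (\ref{eq_kl}), so (\ref{eq_kl}) cannot decide which of them are local minimizers. Our main result provides the exact criterion. We measure the distance between affine classes by
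$$ \delta(K, K_0) = \inf_A \left[ Vol_n( AK \, \triangle \, K_0) + Vol_n( (AK)^{\circ} \, \triangle \, K_0^{\circ} ) \right], $$
where $A$ runs over the invertible affine maps for which the origin is interior to $AK$. This quantity vanishes only when $K$ is an affine image of $K_0$.

\begin{theorem} Let $K_0 \subseteq \RR^n$ be a convex body with barycenter at the origin which is affinely equivalent to a hyperplane section of a symmetric cone $\Omega \subseteq \RR^{n+1}$. Then $K_0$ is a local minimizer of the Mahler volume if and only if no irreducible factor of $\Omega$ is a Lorentz cone. In this case $K_0$ is a strict local minimizer, and all convex bodies $K$ in a neighborhood of $K_0$ satisfy
\begin{equation} c \cdot \delta(K, K_0) \leq \bar{s}(K) - s(K_0) \leq C \cdot \delta(K, K_0), \label{eq_main} \end{equation}
where $c, C > 0$ depend only on $K_0$. \label{thm_main}
\end{theorem}

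When all factors are rays we recover the strict local minimality of the simplex. In high dimensions the local minimizers are numerous, and they may be far from the global minimum.

\begin{corollary} For all sufficiently large $n$:
\begin{enumerate}
\item[(i)] There are at least $\exp(c n^{1/3})$ affinely inequivalent strict local minimizers in $\RR^n$, where $c > 0$ is a universal constant.
\item[(ii)] There is a strict local minimizer $K \subseteq \RR^n$, with equality in (\ref{eq_kl}), such that
$$ s(K) \geq (3/2)^n \cdot s(\Delta^n) \qquad \text{and} \qquad L_K = L_{K^{\circ}} \leq \sqrt{2/3} \cdot L_{\Delta^n}. $$
\end{enumerate} \label{cor_many}
\end{corollary}

The Mahler volume of the cube is at most $(4/e)^n s(\Delta^n)$, which is exponentially smaller than that of the body in (ii). We also see that Klartag's conclusion on the isotropic constants of global minimizers does not extend to local ones. Our next statement shows that small deformations of polytopes, as used in \cite{CLXX}, cannot single out the simplex when $n \geq 5$.

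\begin{proposition} Let $n \geq 5$. There are polytopes $P \subseteq \RR^n$ with arbitrarily many vertices such that $\bar{s}$ has a local minimum at $P$ among the polytopes having no more vertices than $P$. \label{prop_poly}
\end{proposition}

We do not obtain a classification of all local minimizers. In particular, we leave open the case $n = 4$ of Theorem \ref{thm_dim}, the existence of non-strict local minimizers, and the question whether some local minimizer has strict inequality in (\ref{eq_kl}).

\smallskip The proof of Theorem \ref{thm_main} borrows from \cite{NPRZ, KR} the idea of pairing the faces of a body with those of its polar, so that the first-order changes of the two volumes compensate each other. For a polytope the remainder is quadratic in the Hausdorff distance. Our bodies have curved boundaries, and there the remainder could be as large as the main term, as happens for the Euclidean ball. We write it as a bilinear expression involving a Radon transform on the extreme rays of $\Omega$. This transform is compact when there is no Lorentz factor. A rigidity lemma, reminiscent of Gleason's theorem \cite{Gl}, then shows that only affine perturbations make the main term vanish.

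\smallskip Theorem \ref{thm_main} is proven in Sections \ref{sec_cone}--\ref{sec_proof}. Section \ref{sec_ex} contains the examples needed for Theorem \ref{thm_dim} and Corollary \ref{cor_many}, and Section \ref{sec_poly} treats polytopes and low dimensions. We write $\| \cdot \|_K$ for the gauge of $K$, $T^*$ for the transpose of $T$, and $t_{\pm} = \max \{ \pm t, 0 \}$. In Sections \ref{sec_cone}--\ref{sec_proof} the letters $c, C$ stand for positive constants that depend only on $\Omega$ and may change from line to line.

\section{Symmetric cones and a coupling of their faces}
\label{sec_cone}

In this section we recall the structure of symmetric cones from Faraut and Kor\'anyi \cite{FK}, and construct the coupling on which the proof rests. The reader may keep in mind the real symmetric $r \times r$ matrices with the product $(xy + yx)/2$. There, primitive idempotents are rank-one projections, and the group $U$ below is $SO(r)$ acting by conjugation.

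\smallskip The cone $\Omega$ is the set of squares in a Euclidean Jordan algebra $J = J_1 \oplus \ldots \oplus J_k$ of dimension $m = n+1$. The simple ideal $J_i$ has dimension $m_i$, rank $r_i$ and unit $e_i$, and $e = \sum_i e_i$. Lorentz factors are those of rank two. Theorem \ref{thm_main} is trivial for $n = 1$, and until the last paragraph of Section \ref{sec_proof} we assume that
$$ n \geq 2 \qquad \text{and} \qquad r_i \neq 2 \quad \text{for all } i. $$
We use the scalar product $\langle x, y \rangle = \sum_i \frac{m_i}{m r_i} \tr(x_i y_i)$. It satisfies $\langle xw, y \rangle = \langle w, xy \rangle$ and $\langle e_i, e_i \rangle = m_i / m$, and $y \in \Omega$ if and only if $\langle x, y \rangle \geq 0$ for all $x \in \Omega$. Put
$$ \cB = \{ x \in \Omega \, ; \, \langle x, e \rangle = 1 \}, \qquad K_0 = \cB - e \subseteq e^{\perp} \cong \RR^n. $$
Self-duality means that $K_0^{\circ} = -K_0$. We need the following facts from \cite[Chapters III and IV]{FK}.

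\begin{enumerate}
\item[(J1)] Each $x \in J$ is a linear combination of the primitive idempotents in some Jordan frame. The coefficients are the eigenvalues of $x$, and $x \in \Omega$ if and only if they are non-negative. The set of extreme points of $\cB$ is $\cE = \bigcup_i \cE_i$, where each $p \in \cE_i$ is a positive multiple of a primitive idempotent $c_p \in J_i$. Orthogonal elements of $\Omega$ have zero product.
\item[(J2)] The identity component $U$ of the automorphism group of $J$ is a compact group of orthogonal maps. It is the product of the corresponding groups of the $J_i$, and the $i$-th factor is transitive on the ordered Jordan frames of $J_i$.
\item[(J3)] For $q \in \cE_i$ there is an orthogonal Peirce decomposition $J = \RR c_q \oplus J_{1/2}(q) \oplus J_0(q)$, and $J_{1/2}(q)$ is the tangent space of $\cE$ at $q$. The subalgebra $J_0(q)$ has unit $e - c_q$. It is the sum of the ideals $J_j$, $j \neq i$, and of a simple subalgebra of $J_i$ of rank $r_i - 1$. The face $F_q = \cB \cap q^{\perp}$ is a base of its cone of squares.
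\end{enumerate}

The barycenter of $\cB$ is $U$-invariant, so it has the form $\sum_i t_i e_i$. For $x$ uniform in $\cB$, the numbers $\langle x, e_i \rangle$ have the Dirichlet distribution with parameters $m_i$. Hence $t_i = 1$, and $K_0$ has barycenter at the origin. By homogeneity, any body as in Theorem \ref{thm_main} is a linear image of this $K_0$.

Let $z_q \in F_q$ be the multiple of $e - c_q$ that lies in $\cB$. We have
\begin{equation} \langle e - c_q, p \rangle \geq c |p - q|^2 \qquad (p, q \in \cE). \label{eq_curv} \end{equation}
Indeed, the left-hand side equals $\langle c_q, e \rangle |p-q|^2 / 2$ if $p$ and $q$ lie in the same ideal, and it equals one otherwise.

\smallskip Let $\Sigma_{\eps}$ be the compact set of points in the relative boundary of $\cB$ whose second smallest eigenvalue is at least $\eps$, and let $\Sigma = \bigcup_{\eps > 0} \Sigma_{\eps}$. Note that $z_q \in \Sigma_1$. The set $\Sigma$ is a smooth hypersurface in $e + e^{\perp}$, and it is the disjoint union of the relative interiors of the faces $F_q$. The map $\pi: \Sigma \rightarrow \cE$ with $x \in F_{\pi(x)}$ is smooth and $U$-equivariant, and
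\begin{equation} \pi(e + z) = e - \nabla \| z \|_{K_0} \qquad (e + z \in \Sigma). \label{eq_pi} \end{equation}
Let $\mu$ be the cone probability measure on $\partial K_0$, translated by $e$. Almost every element of $J$ has distinct eigenvalues, so $\mu(\Sigma) = 1$. Let $\tau$ be the image of $\mu$ under $\pi$, and disintegrate $\mu = \int \mu_q \, d\tau(q)$ in a $U$-equivariant way. The probability measure $\mu_q$ has a bounded, positive, continuous density in the relative interior of $F_q$. To see this, choose $u(q') \in U$ with $u(q') q = q'$, smoothly in $q'$ near $q$. Then $(q', x) \mapsto u(q') x$ is a chart of $\Sigma$ that extends smoothly to all $x \in F_q$.

\smallskip Let $\cZ = \{ (p,q) \in \cE \times \cE \, ; \, \langle p, q \rangle = 0 \}$ and $\cZ_{ij} = \cZ \cap (\cE_i \times \cE_j)$. By (J2), the set $\cZ_{ij}$ is a single $U$-orbit, except that it is empty when $i = j$ and $m_i = 1$. Let $\sigma$ be the $U$-invariant probability measure on $\cZ$ with
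$$ \sigma(\cZ_{ij}) = \frac{m_i (m_j - \delta_{ij})}{m n}. $$
It is preserved by the flip $(p,q) \mapsto (q,p)$. The conditional law $\sigma_q$ of $p$ given $q$ has support $\cE \cap F_q$.

\begin{lemma} Both marginals of $\sigma$ equal $\tau$. Moreover, there is a positive, continuous, $U$-invariant function $\kappa(x,p)$, defined for $x \in \Sigma$ and $p \in \cE \cap F_{\pi(x)}$, such that with $q = \pi(x)$,
$$ \int \kappa(x,p) \, d\sigma_q(p) = 1, \qquad \int p \, \kappa(x,p) \, d\sigma_q(p) = x, $$
and such that $\int \kappa(x,p) \, d\mu_q(x) = 1$ for all $(p,q) \in \cZ$. \label{lem_coupling}
\end{lemma}

\begin{proof} The convex hull of the support of $\sigma_q$ is $F_q$. Hence the gradient of the logarithmic Laplace transform of $\sigma_q$ is a diffeomorphism from the linear space parallel to $F_q$ onto the relative interior of $F_q$. So there is a unique probability density $\kappa(x,p) = \exp(\langle \theta, p \rangle + t)$ with respect to $\sigma_q$ whose barycenter is $x$. Uniqueness gives invariance, and continuity follows by using the charts above.

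Let $\sigma'$ be the law of $(p, \pi(x))$ under $\kappa(x,p) \, d\sigma_{\pi(x)}(p) \, d\mu(x)$. It remains to show that $\sigma' = \sigma$. Write $x = e + z$ and $w = \nabla \| z \|_{K_0}$. Since $K_0$ is centered, $\int z \, d\mu = 0$. The divergence theorem gives $\int w \, d\mu = 0$ and $\int z \otimes w \, d\mu = {\rm Id}_{e^{\perp}} / n$. On $\cE$, the function $\langle \cdot, e_i \rangle$ is the indicator of $\cE_i$. Thus, by (\ref{eq_pi}),
$$ \sigma'(\cZ_{ij}) = \int \langle x, e_i \rangle \langle \pi(x), e_j \rangle \, d\mu = \frac{m_i m_j}{m^2} - \frac{1}{n} \left( \frac{\delta_{ij} m_i}{m} - \frac{m_i m_j}{m^2} \right) = \sigma(\cZ_{ij}). $$
Both measures are $U$-invariant, so they coincide.
\end{proof}

We now define random vectors $X$ and $Y$. Choose $(p,q)$ according to $\sigma$. Given $(p,q)$, choose $X \in F_q$ and $Y \in F_p$ independently, with laws $\kappa(x,p) d\mu_q(x)$ and $\kappa(y,q) d\mu_p(y)$. By Lemma \ref{lem_coupling}, both $X$ and $Y$ have law $\mu$, and
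\begin{equation} \langle \pi(X), \pi(Y) \rangle = 0, \qquad \EE [ \pi(Y) \, | \, X ] = X, \qquad \EE [ \pi(X) \, | \, Y ] = Y. \label{eq_mart} \end{equation}

\section{The gauge of a nearby body}
\label{sec_gauge}

In this section we estimate the gradients of the gauges of $K$ and $K^{\circ}$ when $K$ is near $K_0$. For a convex body $K \subseteq e^{\perp}$ with the origin in its interior and for $x, y \in J$, set
$$ f(x) = \max_{\eta \in e - K^{\circ}} - \langle \eta, x \rangle, \qquad g(y) = \max_{\xi \in e + K} - \langle \xi, y \rangle. $$
These functions are convex and positively homogeneous, and adding $te$ to the argument lowers their value by $t$. For $z \in e^{\perp}$ we have $f(e+z) = \| z \|_K - 1$ and $g(e + z) = \| z \|_{-K^{\circ}} - 1$. Replacing $K$ by $-K^{\circ}$ interchanges $f$ and $g$, so each estimate below has a dual version. Our measure of the size of the perturbation is
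$$ N = N(K) = \int (|f| + |g|) \, d\mu. $$
Convex functions that converge in $L^1_{loc}$ converge locally uniformly. Therefore $N(K) \rightarrow 0$ if and only if $K \rightarrow K_0$. From now on $K$ lies in a small neighborhood of $K_0$, and in particular $f$ and $g$ are $C$-Lipschitz.

For $x, y \in \Sigma$, let $\eta(x) \in e - K^{\circ}$ and $\xi(y) \in e + K$ be measurable choices of the maximizers above. They are unique $\mu$-almost everywhere. Denote
$$ a(y) = \xi(y) - \pi(y), \qquad b(x) = \eta(x) - \pi(x). $$
Thus $\langle a(y), y \rangle = -g(y)$ and $\langle b(x), x \rangle = -f(x)$. The definition of the polar body gives $\langle \xi(y), \eta(x) \rangle \geq 0$ for all $x$ and $y$. Expanding this product and using (\ref{eq_mart}), we obtain the basic identity
\begin{equation} 0 \leq \EE \langle \xi(Y), \eta(X) \rangle = - \int (f + g) \, d\mu + \EE \langle a(Y), b(X) \rangle. \label{eq_key} \end{equation}
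Let $a_0(y)$ and $b_0(x)$ be the orthogonal projections of $a(y)$ and $b(x)$ onto $J_0(\pi(y))$ and $J_0(\pi(x))$, respectively.

\begin{proposition} We have $\displaystyle \int \left( |a_0| + |b_0| + |a|^2 + |b|^2 \right) d\mu \leq C N$. \label{prop_est}
\end{proposition}

The proof requires two lemmas. Put $\omega(q) = \int (|f| + |g|) \, d\mu_q$, so that $\int \omega \, d\tau = N$. The $L^1$-norm of a convex function controls its absolute value on compact subsets of the interior, and its negative part everywhere. Hence
\begin{equation} |f|, |g| \leq C \omega(q) \quad \text{on } F_q \cap \Sigma_{1/2}, \qquad \qquad f, g \geq - C \omega(q) \quad \text{on } F_q. \label{eq_face} \end{equation}

\begin{lemma} Let $\Lambda \geq 1$. If $K$ is close enough to $K_0$, then there is a function $\omega^{\sharp} \geq \omega$ on $\cE$ with $\int \omega^{\sharp} d\tau \leq C_{\Lambda} N$ such that
$$ \omega(q') \leq \omega^{\sharp}(q) + |q - q'|^2 / \Lambda \qquad (q, q' \in \cE). $$ \label{lem_env}
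\end{lemma}

\begin{proof} Let $S$ range over the Lie algebra of $U$, and let $x \in \cB$. The function $S \mapsto f(x + Sx)$ is convex, so $|f(x)|$ is at most $C$ times the average of $|f(x + Sx)|$ over any ball $\{ |S| \leq t \}$. Also $|f(x + Sx) - f(e^S x)| \leq C |S|^2$. The same holds for $g$. Integrating with respect to $\mu_q$, we find that
$$ \omega(q) \leq C \cdot \mathop{\rm average}_{|S| \leq t} \, \omega(e^S q) + C t^2. $$
Suppose that $\omega(q) > 0$ and take $t = c \sqrt{\omega(q)}$, so that the last term can be absorbed. Let $D_q \subseteq \cE$ be the closed ball of radius $\sqrt{\Lambda \omega(q)}$ around $q$. This radius is small, and the map $S \mapsto e^S q$ is a submersion into $\cE$ at $S = 0$. Therefore
\begin{equation} \omega(q) \, \tau(D_q) \leq C_{\Lambda} \int_{D_q} \omega \, d\tau. \label{eq_sub} \end{equation}
By the Vitali covering lemma there are disjoint balls $D_{q_1}, D_{q_2}, \ldots$ such that each $D_q$ lies in a five-fold dilate $5 D_{q_l}$ with $\omega(q) \leq 4 \omega(q_l)$. Define $\omega^{\sharp} = 4 \sum_l \omega(q_l) 1_{5 D_{q_l}}$. The bound for its integral follows from (\ref{eq_sub}) and the doubling property of $\tau$. Now let $\omega(q') > 0$. If $q \in D_{q'}$ then $\omega(q') \leq \omega^{\sharp}(q)$, and otherwise $\omega(q') < |q - q'|^2 / \Lambda$.
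\end{proof}

\begin{lemma} For any $U$-invariant probability measure $\nu$ on $\cB$ we have $\int f_+ d\nu \leq C N$. \label{lem_ext}
\end{lemma}

\begin{proof} Let $p \in \cE$ and choose $\eta \in e - K^{\circ}$ with $\langle \eta, p \rangle = -f(p)$. Put $y = (1-t) z_p + t \eta$, where $t > 0$ is a small constant. Let $\lambda$ be the least eigenvalue of $y$ and write $y = \lambda e + (1 - \lambda) y'$. Since $y$ is close to $z_p$, we have $|\lambda| \leq 1/2$ and $y' \in \Sigma_{1/2}$. Set $p' = \pi(y')$.

Note that $g(\eta) \leq 0$. By convexity and (\ref{eq_face}),
$$ -\lambda = g(y) - (1 - \lambda) g(y') \leq (1-t) g(z_p) - (1 - \lambda) g(y') \leq C \omega(p) + C \omega(p'). $$
On the other hand $y' - (e - c_{p'})/2 \in \Omega$, and (\ref{eq_curv}) yields
$$ -t f(p) = \langle y, p \rangle = \lambda + (1 - \lambda) \langle y', p \rangle \geq \lambda + c |p - p'|^2. $$
Hence $t f(p) \leq C \omega(p) + C \omega(p') - c |p - p'|^2$. We now fix $\Lambda \geq \max \{ 1, C/c \}$ in Lemma \ref{lem_env}, and obtain $f(p) \leq C \omega^{\sharp}(p)$. Thus the average of $f_+$ over each orbit $\cE_i$ is at most $CN$. Any $x \in \cB$ is a convex combination of points of $\cE$, so the same bound holds for the average of the convex function $f_+$ over the orbit of $x$.
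\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_est}] It suffices to treat $b$. For $x \in \Sigma$ with $q = \pi(x)$, set
$$ \psi(x) = \langle \eta(x), z_q \rangle + f(z_q) \geq 0. $$
By (\ref{eq_face}), we have $\langle \eta(x), z \rangle \geq -f(z) \geq -C \omega(q)$ for all $z$ in a relative ball of $F_q$ of radius $c$ around $z_q$. Applying this also to $2 z_q - z$, we get $|\langle \eta(x), z \rangle| \leq 2 \psi(x) + C \omega(q)$ on that ball. The ball spans $J_0(q)$, and therefore
\begin{equation} |b_0(x)| \leq C \psi(x) + C \omega(q). \label{eq_b0} \end{equation}
For $w$ in the relative boundary of $F_q$, put $x_t = z_q + t (w - z_q)$ and $h(t) = f(x_t)$. As $-\eta(x_t)$ is a subgradient of $f$, we have $\psi(x_t) = t h'(t) - h(t) + h(0)$ for almost all $t \in (0,1)$. By (\ref{eq_face}),
$$ \int_0^1 \psi(x_t) \, dt = h(1) + h(0) - 2 \int_0^1 h(t) \, dt \leq f_+(w) + C \omega(q). $$
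Let $\nu_q$ be the cone measure on the relative boundary of $F_q$ with respect to $z_q$. Since $\mu_q$ has a bounded density, polar coordinates give $\int \psi \, d\mu_q \leq C \int f_+ d\nu_q + C \omega(q)$. We integrate over $q$ and apply Lemma \ref{lem_ext} to $\nu = \int \nu_q \, d\tau(q)$. Together with (\ref{eq_b0}), this shows that $\int |b_0| \, d\mu \leq CN$.

\smallskip Next, let $v$ be the component of $b(x)$ in $J_{1/2}(q)$, which is also the component of $\eta(x)$. For any $q' \in \cE$ we have $\langle \eta(x), z_{q'} \rangle \geq -C \omega(q')$ by (\ref{eq_face}), while $|\langle \eta(x), e - c_q \rangle| \leq C |b_0(x)|$. By Lemma \ref{lem_env},
$$ \langle \eta(x), c_{q'} - c_q \rangle \leq C \left( |b_0(x)| + \omega^{\sharp}(q) + |q - q'|^2 \right). $$
According to (J3) we may choose $q'$ with $c_{q'} = c_q + t v + O(t^2 |v|^2)$. Taking $t$ to be a small constant, we get $|v|^2 \leq C |b_0(x)| + C \omega^{\sharp}(q)$. Finally $\langle b(x), e \rangle = 0$, so the component of $b(x)$ along $c_q$ is at most $C |b_0(x)|$. As $b$ is bounded, we conclude that $|b(x)|^2 \leq C |b_0(x)| + C \omega^{\sharp}(q)$. It remains to integrate.
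\end{proof}

In what follows we consider a sequence of bodies $K \rightarrow K_0$ with $N(K) > 0$. We omit the index, and limits and the symbol $o(\cdot)$ refer to this sequence.

\begin{corollary} The fields $a / \sqrt{N}$ and $b / \sqrt{N}$ tend weakly to zero in $L^2(\mu)$. \label{cor_weak}
\end{corollary}

\begin{proof} They are bounded in $L^2(\mu)$ by Proposition \ref{prop_est}, so it suffices to test against a smooth, compactly supported field $\varphi$ on $\Sigma$. By (\ref{eq_pi}), $b(e+z)$ is the gradient of the homogeneous function $\| z \|_{K_0} - \| z \|_K$. Extend $\varphi$ radially with a smooth cut-off and integrate by parts in $e^{\perp}$. This gives $|\int \langle b, \varphi \rangle d\mu| \leq C_{\varphi} \int |f| d\mu = o(\sqrt{N})$. The same argument applies to $a$.
\end{proof}

\section{The Radon transform and rigidity}
\label{sec_radon}

In this section we use the absence of Lorentz factors. The Radon transform of a function $h$ on $\cE$ is
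$$ R h(q) = \int h(p) \, d\sigma_q(p). $$
It is self-adjoint on $L^2(\tau)$, and it acts on vector-valued functions coordinatewise. More generally, let $\Theta(p,q)$ be a linear operator on $J$ that depends continuously on $(p,q) \in \cZ$, with $\Theta(up, uq) = u \Theta(p,q) u^{-1}$ for $u \in U$. For $h: \cE \rightarrow J$ we put $R_{\Theta} h(q) = \int \Theta(p,q) h(p) \, d\sigma_q(p)$.

\begin{lemma} The operator $R$ is compact on $L^2(\tau)$, and $R_{\Theta}^2$ is compact on $L^1(\tau ; J)$. \label{lem_compact}
\end{lemma}

\begin{proof} Fix $q$, choose $p$ according to $\sigma_q$, and then choose $q'$ according to $\sigma_p$. We claim that the law of $q'$ is absolutely continuous with respect to $\tau$. Condition on the ideals containing $p$ and $q'$. If one of the two steps changes the ideal, then the law of $q'$ is $U$-invariant and the claim is clear.

Otherwise all three points lie in one set $\cE_i$, and necessarily $r_i \geq 3$. The possible pairs $(p, q')$ form a real-analytic manifold, on which their law has a smooth density. This manifold is connected, since by (J2) and (J3) it is a bundle with connected base and fiber. The map $(p, q') \mapsto q'$ is onto $\cE_i$: the element $c_q + c_{q'}$ has rank at most $2 < r_i$, so some $p \in \cE_i$ is orthogonal to both $q$ and $q'$. By Sard's theorem this map is a submersion somewhere, and by analyticity it is a submersion almost everywhere. The claim follows.

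Thus $R^2$ and $R_{\Theta}^2$ are integral operators whose kernels are equivariant and integrable in each variable. Lift functions on each orbit $\cE_i$ to the compact group $U$. The two operators become finite matrices of convolutions with functions in $L^1(U)$. Such convolutions are compact on $L^1(U)$ and on $L^2(U)$, being norm limits of convolutions with continuous functions. Finally, a self-adjoint operator whose square is compact is itself compact.
\end{proof}

\begin{remark}{\rm For a Lorentz cone, $\cE$ is a sphere and $R$ is composition with the antipodal map, so Lemma \ref{lem_compact} fails.}
\end{remark}

\begin{proposition} Along any sequence $K \rightarrow K_0$ with $N > 0$ we have $\EE \langle a(Y), b(X) \rangle = o(N)$. Consequently,
\begin{equation} 0 \leq \EE \langle \xi(Y), \eta(X) \rangle = - \int (f+g) \, d\mu + o(N). \label{eq_key2} \end{equation} \label{prop_quad}
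\end{proposition}

\begin{proof} The conditional probability $\PP(X \not\in \Sigma_{\eps} \, | \, p, q)$ is constant on each of the finitely many orbits $\cZ_{ij}$. Hence its maximum $\theta(\eps)$ tends to zero with $\eps$. By conditional independence, the Cauchy--Schwarz inequality and Proposition \ref{prop_est},
$$ \EE \left[ |a(Y)| \, |b(X)| \, 1_{\{ X \not\in \Sigma_{\eps} \}} \right] \leq \sqrt{\theta(\eps)} \cdot \| a \|_{L^2(\mu)} \| b \|_{L^2(\mu)} \leq C \sqrt{\theta(\eps)} \cdot N, $$
and likewise for the event $Y \not\in \Sigma_{\eps}$. We may thus fix $\eps$ and restrict attention to $X, Y \in \Sigma_{\eps}$.

The law of $(X,Y)$ has density $\kappa(x, \pi(y)) \kappa(y, \pi(x))$ with respect to the measure $\int \mu_q \otimes \mu_p \, d\sigma(p,q)$, whose marginals equal $\mu$. By the Stone--Weierstrass theorem, on the compact set under consideration this density is within any $\eps' > 0$ of a finite sum of products $\varphi_1(x) \varphi_2(y)$ of continuous functions. The approximation costs at most $C \eps' N$. A single product contributes $\int \langle R \tilde{a}, \tilde{b} \rangle d\tau$, where
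$$ \tilde{a}(p) = \int_{\Sigma_{\eps}} \varphi_2 \, a \, d\mu_p, \qquad \tilde{b}(q) = \int_{\Sigma_{\eps}} \varphi_1 \, b \, d\mu_q. $$
By Corollary \ref{cor_weak}, $\tilde{a} / \sqrt{N}$ and $\tilde{b} / \sqrt{N}$ tend weakly to zero in $L^2(\tau)$. Since $R$ is compact, this contribution is $o(N)$. Now (\ref{eq_key2}) follows from (\ref{eq_key}).
\end{proof}

We turn to the perturbations for which the right-hand side of (\ref{eq_key2}) is negligible. A {\it section} is a function $\alpha \in L^1(\tau ; J)$ with $\alpha(p) \in J_0(p)$. The operator $M_q = \int p \otimes p \, d\sigma_q(p)$ is positive-definite on $J_0(q)$, and we define a transform on sections by
$$ \cR \alpha(q) = M_q^{-1} \int \langle \alpha(p), q \rangle \, p \, d\sigma_q(p). $$
It has the form $R_{\Theta}$, so $\cR^2$ is compact.

\begin{lemma}[``Rigidity''] Let $\alpha, \beta$ be sections with $\beta + \cR \alpha = 0$ and $\alpha + \cR \beta = 0$. Then there is a linear map $T: J \rightarrow J$ with $T^* e = 0$ such that
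\begin{equation} \langle \alpha(p), q \rangle = \langle T p, q \rangle = - \langle p, \beta(q) \rangle \qquad ((p,q) \in \cZ). \label{eq_rigid} \end{equation} \label{lem_rigid}
\end{lemma}

\begin{proof} Both sections lie in the kernel of ${\rm Id} - \cR^2$. This kernel is finite-dimensional and $U$-invariant, so its elements have continuous representatives. Set $W(p,q) = \langle \alpha(p), q \rangle + \langle p, \beta(q) \rangle$. The two equations say that $\int W p \, d\sigma_q(p) = 0$ and $\int W q \, d\sigma_p(q) = 0$. Hence $\int W^2 d\sigma = 0$ and $W \equiv 0$.

Let $\cH$ be the space of continuous functions on $\cZ$ that are {\it separately linear}, meaning that when either variable is fixed, they are restrictions of linear functionals in the other. We have just seen that $\langle \alpha(p), q \rangle$ defines an element of $\cH$. Conversely, each element of $\cH$ arises in this way from a solution of the two equations. Thus $\dim \cH < \infty$. Let us show that every $H \in \cH$ is the restriction of a bilinear form. By (J3), we may treat each $\cZ_{ij}$ separately. When $i \neq j$ we have $\cZ_{ij} = \cE_i \times \cE_j$, and it suffices to expand $q$ in a basis of $J_j$ contained in $\cE_j$.

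\smallskip Let $i = j$, so that $r = r_i \geq 3$, and let $\cH_i \subseteq \cH$ consist of the functions supported in $\cZ_{ii}$. Extend them to orthogonal pairs of points on extreme rays, homogeneously of degree one in each variable. Let $G$ be the identity component of the linear automorphism group of the cone $\Omega \cap J_i$. It is closed under transposition, and it is the product of the positive scalars and a semisimple group. The formula
$$ (\gamma H)(p,q) = H(\gamma^{-1} p, \gamma^* q) \qquad (\gamma \in G) $$
makes $\cH_i$ a finite-dimensional representation of $G$ on which the scalars act trivially.

Fix a Jordan frame $c_1, \ldots, c_r$ of $J_i$. By \cite[Section VI.3]{FK}, the Lie algebra of $G$ has the root space decomposition $\mathfrak{n}^* \oplus \mathfrak{m} \oplus \mathfrak{a} \oplus \mathfrak{n}$. Here $\mathfrak{a}$ is spanned by the multiplications by the $c_l$, the algebra $\mathfrak{m}$ annihilates every $c_l$, and $\mathfrak{n} c_r = \mathfrak{n}^* c_1 = 0$. (For matrices, $\mathfrak{n}$ consists of the strictly lower triangular ones.) The functional $\phi(H) = H(c_r, c_1)$ is therefore an $\mathfrak{a}$-weight vector in the dual representation $\cH_i^*$, annihilated by $\mathfrak{m} \oplus \mathfrak{n}$. It generates $\cH_i^*$, because $G$ is transitive on the orthogonal pairs of extreme rays. So $\cH_i^*$ is obtained from $\phi$ by repeatedly applying $\mathfrak{n}^*$, and the weight space of $\phi$ is one-dimensional. By Weyl's theorem, $\cH_i^*$ is a direct sum of irreducible representations. The vector $\phi$ must lie in one of them, and hence $\cH_i^*$ and $\cH_i$ are irreducible. The restrictions of bilinear forms constitute a non-zero invariant subspace, so they exhaust $\cH_i$.

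\smallskip This proves (\ref{eq_rigid}) for some $T$. For $w \in J$ and $(p,q) \in \cZ$ we have $\langle w p, q \rangle = \langle w, pq \rangle = 0$. We may thus subtract from $T$ the multiplication by $w = T^* e$, after which $T^* e = 0$.
\end{proof}

\section{Local minimality}
\label{sec_proof}

In this section we prove Theorem \ref{thm_main}. We first relate the Mahler volume to the integral in (\ref{eq_key2}). In polar coordinates,
\begin{equation} \frac{Vol_n(K)}{Vol_n(K_0)} = \int (1+f)^{-n} d\mu, \qquad \frac{Vol_n(K \triangle K_0)}{Vol_n(K_0)} = \int \left| (1+f)^{-n} - 1 \right| d\mu, \label{eq_polar} \end{equation}
and the same formulae hold for $K^{\circ}$, $K_0^{\circ}$ and $g$.

\begin{lemma} Along any sequence $K \rightarrow K_0$ with $N > 0$,
$$ \log \frac{\bar{s}(K)}{s(K_0)} \geq -n \int (f+g) \, d\mu - o(N). $$ \label{lem_jensen}
\end{lemma}

\begin{proof} By (\ref{eq_polar}) and Jensen's inequality, $\log (s(K) / s(K_0)) \geq -n \int (f+g) d\mu$. Let $z$ be the Santal\'o point of $K$ and let $w$ be the barycenter of $K^{\circ}$. Since $K_0^{\circ}$ is centered, $z \rightarrow 0$, and $|w| \leq C N$ by (\ref{eq_polar}). Using Jensen's inequality again,
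$$ Vol_n((K - z)^{\circ}) = \int_{K^{\circ}} (1 - \langle z, y \rangle)^{-(n+1)} dy \geq Vol_n(K^{\circ}) \cdot e^{(n+1) \langle z, w \rangle}. $$
Thus $\log \bar{s}(K) \geq \log s(K) - o(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}] The upper bound in (\ref{eq_main}) follows from $\bar{s}(K) \leq s(AK)$. Let $d(K) = \inf_A N(AK)$, with $A$ as in the definition of $\delta$. By (\ref{eq_polar}) we have $\delta(K, K_0) \leq C d(K)$ near $K_0$. So for the lower bound it suffices to show that $\bar{s}(K) - s(K_0) \geq c \, d(K)$ near $K_0$. This is clear when $d(K) = 0$, as then $K$ is an affine image of $K_0$.

Suppose that there is no such constant. Passing to affine images, we obtain a sequence $K \rightarrow K_0$ with
\begin{equation} 0 < N \leq 2 d(K) \qquad \text{and} \qquad \bar{s}(K) \leq s(K_0) + o(N). \label{eq_contra} \end{equation}
Lemma \ref{lem_jensen} gives $-\int (f+g) d\mu \leq o(N)$, and by (\ref{eq_key2}),
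\begin{equation} \EE \langle \xi(Y), \eta(X) \rangle = o(N). \label{eq_small} \end{equation}

{\it Step 1: The perturbation is asymptotically linear.} Let $\bar{a}(p)$ be the average of $a$ over $F_p \cap \Sigma_{1/2}$ with respect to $\mu_p$, and define $\bar{b}(q)$ similarly. By convexity,
\begin{equation} p + \bar{a}(p) \in e + K, \qquad q + \bar{b}(q) \in e - K^{\circ}. \label{eq_points} \end{equation}
Let $N \alpha(p)$ and $N \beta(q)$ be the projections of $\bar{a}(p)$ and $\bar{b}(q)$ onto $J_0(p)$ and $J_0(q)$. By Proposition \ref{prop_est}, the sections $\alpha$ and $\beta$ are bounded in $L^1$. By Corollary \ref{cor_weak}, $\bar{a} / \sqrt{N}$ and $\bar{b} / \sqrt{N}$ tend weakly to zero in $L^2(\tau)$. For $(p,q) \in \cZ$, set
$$ D(p,q) = \langle p + \bar{a}(p), q + \bar{b}(q) \rangle = N \langle \alpha(p), q \rangle + N \langle p, \beta(q) \rangle + \langle \bar{a}(p), \bar{b}(q) \rangle. $$
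Since $\langle \xi, \eta \rangle \geq 0$ and $\kappa \geq c$ over $\Sigma_{1/2}$, we learn from (\ref{eq_small}) that $\int |D| \, d\sigma = o(N)$. Multiply the last formula by $p$ and integrate with respect to $\sigma_q$:
$$ N M_q (\cR \alpha + \beta)(q) = \int D(p,q) \, p \, d\sigma_q(p) - \left( \int p \otimes \bar{a}(p) \, d\sigma_q(p) \right) \bar{b}(q). $$
The matrix in parentheses is the Radon transform of $p \otimes \bar{a}(p)$. By Lemma \ref{lem_compact} its $L^2$-norm is $o(\sqrt{N})$. Hence the right-hand side is $o(N)$ in $L^1(\tau)$. Thus $\beta + \cR \alpha \rightarrow 0$ in $L^1$, and by symmetry $\alpha + \cR \beta \rightarrow 0$.

It follows that $\alpha - \cR^2 \alpha \rightarrow 0$. Since $\cR^2$ is compact, along a subsequence $\alpha$ and $\beta$ converge in $L^1$ to sections $\alpha_{\infty}$ and $\beta_{\infty}$. These satisfy the assumptions of Lemma \ref{lem_rigid}, which provides a linear map $T$. By linearity, (\ref{eq_rigid}) implies that
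\begin{equation} \langle \alpha_{\infty}(p), y \rangle = \langle Tp, y \rangle \quad (y \in F_p), \qquad \langle \beta_{\infty}(q), x \rangle = - \langle T^* q, x \rangle \quad (x \in F_q). \label{eq_lin} \end{equation}

{\it Step 2: Removing the linear part.} As $T^* e = 0$, the relation $e + K' = ({\rm Id} - NT)(e + K)$ defines an affine image $K' \subseteq e^{\perp}$ of $K$, and $K' \rightarrow K_0$. Let $f', g', N'$ be the quantities associated with $K'$. By (\ref{eq_contra}) we have $N' \geq N/2$.

By (\ref{eq_points}), the point $({\rm Id} - NT)(p + \bar{a}(p))$ lies in $e + K'$. So for $y \in F_p$, by (\ref{eq_lin}),
$$ -g'(y) \leq \langle ({\rm Id} - NT)(p + \bar{a}(p)), y \rangle = N \langle \alpha(p) - \alpha_{\infty}(p), y \rangle + O( N |\bar{a}(p)| ). $$
Here the implied constants may depend on $T$. Next, the vector $\eta' = ({\rm Id} - N T^*)^{-1} (q + \bar{b}(q))$ is non-negative on $e + K'$, and $\langle \eta', e \rangle = 1 + O(N)$. Therefore $\eta' / \langle \eta', e \rangle \in e - (K')^{\circ}$, and for $x \in F_q$,
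$$ -\langle \eta', e \rangle f'(x) \leq \langle \eta', x \rangle = N \langle \beta(q) - \beta_{\infty}(q), x \rangle + O( N |\bar{b}(q)| + N^2 ). $$
Integrating these two estimates, we get $\int (f'_- + g'_-) \, d\mu = o(N)$. Finally, (\ref{eq_key2}) applied to the sequence $K'$ shows that $\int (f' + g') \, d\mu \leq o(N')$. Consequently,
$$ N' = \int (f' + g') \, d\mu + 2 \int (f'_- + g'_-) \, d\mu \leq o(N') + o(N). $$
This contradicts $N' \geq N/2 > 0$, and (\ref{eq_main}) is proven.

\smallskip Since $s \geq \bar{s}$, the body $K_0$ is a local minimizer. If $s(K) = s(K_0)$ for a nearby $K$, then by (\ref{eq_main}) the body $K$ is an affine image of $K_0$ whose Santal\'o point is the origin. So $K$ is a linear image of $K_0$, and the local minimum is strict.

\smallskip It remains to consider a cone with a Lorentz factor. Then $K_0$ is affinely equivalent to a Euclidean ball of dimension at least two, or to the join of such a ball with another compact convex set. The invariant $\bar{s}$ is multiplicative under joins, up to a factor that depends only on the dimensions \cite[Section 4]{Kl}. Replace the ball by a nearby body that is not an ellipsoid. By the equality case of Santal\'o's inequality \cite{MP}, this strictly decreases $\bar{s}$. After a small translation we obtain bodies arbitrarily close to $K_0$ with a smaller Mahler volume.
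\end{proof}

\section{Examples}
\label{sec_ex}

In this section we compute the Mahler volumes of the local minimizers found above. An irreducible symmetric cone of rank $r$ has dimension $m = r + d r (r-1)/2$, where $d = 1,2,4,8$ for real, complex, quaternionic and octonionic matrices. With respect to the Lebesgue measure of the trace form, the integral of $e^{-\tr(x)}$ over this cone equals
$$ (2 \pi)^{(m-r)/2} \prod_{j=0}^{r-1} \Gamma(1 + jd/2), $$
see \cite[Theorem VII.1.1]{FK}. We insert this into Klartag's formula for the Mahler volume as a product of two Laplace transforms \cite[Proposition 2.2]{Kl}, at the points $e$ and $-\sum_i (m_i / r_i) e_i$. For a centered section $K$ of a symmetric cone, the result is
\begin{equation} \frac{s(K)}{s(\Delta^n)} = \prod_{i=1}^k \rho_i, \qquad \rho_i = \left( \frac{r_i}{m_i} \right)^{m_i} (2 \pi)^{m_i - r_i} \prod_{j=0}^{r_i - 1} \Gamma(1 + j d_i / 2)^2. \label{eq_ratio} \end{equation}
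A ray contributes the factor $\rho = 1$. Since $K^{\circ}$ is a linear image of $K$, the equality in (\ref{eq_kl}) reads
\begin{equation} L_K = L_{K^{\circ}} = \left( s(\Delta^n) / s(K) \right)^{1/(2n)} \cdot L_{\Delta^n}. \label{eq_L} \end{equation}

The first example is the six-dimensional cone of real positive semi-definite $3 \times 3$ matrices, for which $\rho = \pi^4 / 32$. Its product with $n - 5$ rays is a symmetric cone in $\RR^{n+1}$ that is not polyhedral and has no Lorentz factor. Theorem \ref{thm_main} and \cite[Theorem 1.4]{Kl} thus prove the first part of Theorem \ref{thm_dim}.

\begin{proof}[Proof of Corollary \ref{cor_many}] Let $\ell$ be maximal with $\sum_{r=3}^{\ell} r(r+1)/2 \leq n+1$, so that $\ell \geq c n^{1/3}$. For each subset of $\{ 3, \ldots, \ell \}$, take the product of the real matrix cones with these ranks and complete the dimension with rays. These $2^{\ell - 2}$ cones are pairwise non-isomorphic, so their sections are affinely inequivalent. This proves (i).

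For the octonionic cone, $m = 27$ and
$$ \rho = (2 \pi)^{24} \cdot (4! \cdot 8!)^2 / 9^{27} > (1.57)^{27}. $$
Take the product of $\lfloor (n+1)/27 \rfloor$ copies of this cone and complete the dimension with rays. Now (ii) follows from (\ref{eq_ratio}) and (\ref{eq_L}).
\end{proof}

\section{Polytopes and low dimensions}
\label{sec_poly}

In this section we prove Proposition \ref{prop_poly} and the second part of Theorem \ref{thm_dim}. We work in the Banach--Mazur compactum of affine classes of convex bodies in $\RR^n$. The classes of polytopes with at most $\ell$ vertices form a closed subset $\cC_{\ell}$, and $\bigcup_{\ell} \cC_{\ell}$ is dense.

\begin{lemma} Let $K_0$ be a strict local minimizer. Then for all large $\ell$ there is a polytope $P_{\ell}$ at which the restriction of $\bar{s}$ to $\cC_{\ell}$ has a local minimum, and the classes of $P_{\ell}$ converge to that of $K_0$. \label{lem_approx}
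\end{lemma}

\begin{proof} The Santal\'o point of $K_0$ is the origin. By the continuity of the Santal\'o point, the class of $K_0$ is the unique minimizer of $\bar{s}$ in some compact neighborhood $\mathcal{U}$. Let $P_{\ell}$ minimize $\bar{s}$ on $\cC_{\ell} \cap \mathcal{U}$. By density, $\bar{s}(P_{\ell}) \rightarrow \bar{s}(K_0)$. Hence the classes of $P_{\ell}$ converge to that of $K_0$, and eventually they are interior to $\mathcal{U}$.
\end{proof}

If $K_0$ is not a polytope, then the number of vertices of $P_{\ell}$ tends to infinity. Proposition \ref{prop_poly} thus follows from the first part of Theorem \ref{thm_dim}.

\smallskip The low-dimensional argument is that of Chen, Li, Xi and Xu, applied to local instead of global minimizers. We use the following statement from \cite[Section 3 and Lemma 4.1]{CLXX}, which is based on the work of Meyer and Reisner \cite{MR1} on shadow systems. Let $P \subseteq \RR^3$ be a polytope and $\theta$ a unit vector. Let $v$ be a function on the vertices of $P$ that is affine on each facet not parallel to $\theta$. Then for small $|t|$ the convex hull $P_t$ of the points $x + t v(x) \theta$ has the combinatorial type of $P$. Moreover, if $\bar{s}(P_t)$ has a local minimum at $t = 0$, then $v$ is the restriction of a single affine function.

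\begin{proof}[Proof of Theorem \ref{thm_dim} for $n \leq 3$] The case $n = 1$ is trivial. Suppose that $\bar{s}$ has a local minimum at a polytope $P \subseteq \RR^3$ within its combinatorial type. Let $V, E, F$ be the numbers of vertices, edges and facets of $P$, and let $j(P)$ be the largest number of vertices of a facet. Choose $\theta$ parallel to such a facet. Any other facet with $j$ vertices imposes at most $j - 3$ linear conditions on $v$. By Euler's formula, the space of admissible $v$ has dimension at least
$$ V - (2E - 3F) + j(P) - 3 = F - V + j(P) + 1. $$
This dimension is at most four, and therefore
\begin{equation} j(P) \leq V - F + 3. \label{eq_count} \end{equation}

Now let $n = 3$ and let $P = P_{\ell}$ be as in Lemma \ref{lem_approx}, with Santal\'o point at the origin. If $Q$ is close to $P^{\circ}$ and has the same combinatorial type, then $s(Q) \geq \bar{s}(Q^{\circ}) \geq \bar{s}(P) = s(P^{\circ})$. Taking $Q$ to be a translate of $P^{\circ}$, we see that the Santal\'o point of $P^{\circ}$ is the origin. Hence $\bar{s}$ has a local minimum at $P^{\circ}$ within its combinatorial type. Adding (\ref{eq_count}) for $P$ and for $P^{\circ}$, we get $j(P) + j(P^{\circ}) \leq 6$. So $P$ is both simplicial and simple, and it is a tetrahedron.

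When $n = 2$, consider the pyramid over the polygon $P_{\ell}$. By the multiplicativity of $\bar{s}$ under joins, it is a local minimizer within its combinatorial type. It has $V = F$, so (\ref{eq_count}) shows that $P_{\ell}$ is a triangle. In both cases the class of $K_0$ is a limit of classes of simplices, and hence $K_0$ is a simplex.
\end{proof}

\end{document}
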